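\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\ftwo}{\mathbb F_2}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\ark}{\widetilde{\mathrm{rk}}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cL}{\mathcal L}
\newcommand{\bV}{\mathbf V}

\title{Linear Randomized Communication\\ with Polynomial Approximate Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how large the randomized communication complexity of a total Boolean function can be when its matrix has small approximate rank. For every $\delta>0$ we construct XOR functions on $n$-bit inputs that have approximate rank $O(n^{3+\delta})$ and require $\Omega(n)$ bits of communication. The log-approximate-rank conjecture thus fails by the largest possible margin, $O(\log n)$ against $\Theta(n)$. The previous separation, due to Chattopadhyay, Mande and Sherif, was $O(\log n)$ against $\Theta(\sqrt n)$.

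In terms of the approximate rank $r$, our construction raises the known lower bound from $\Omega(r^{1/4})$ to $\Omega((r/\log r)^{1/3})$. Chattopadhyay, Garg and Sherif had proved a linear lower bound and a cubic gap for parity decision trees, and had left the communication setting open. We also show that $O((r\log r)^{2/3})$ bits always suffice, which improves the general upper bound $O(r)$.
\end{abstract}

\section{Introduction}
Rank is one of the main tools for proving communication lower bounds. For randomized protocols the appropriate notion is approximate rank, whose logarithm bounds private-coin communication from below~\cite{Kra96}. The log-approximate-rank conjecture~\cite{LS09} asserted that this bound is polynomially tight for total functions. It was disproved by Chattopadhyay, Mande and Sherif~\cite{CMS20}. In this paper we ask how far from tight the bound can be.

\begin{definition}[Randomized communication complexity]
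For a matrix $F$ with entries in $\{0,1\}$, let $R(F)$ be the least number of bits exchanged by a public-coin protocol in which Alice holds $x$, Bob holds $y$, and the last bit sent equals $F(x,y)$ with probability at least $2/3$ for all $x,y$. The number of rounds is unrestricted.
\end{definition}

\begin{definition}[Approximate rank]
The \emph{approximate rank} $\ark(F)$ is the least rank of a real matrix $M$ with $|M(x,y)-F(x,y)|\le1/3$ for all $x,y$.
\end{definition}

On $n$-bit inputs $R(F)\le n+1$. Also $R(F)=O(\ark(F))$, even for deterministic protocols~\cite{GS21}. The most extreme behavior that these two bounds allow is $R(F)=\Theta(n)$ together with $\log\ark(F)=\Theta(\log n)$.

\subsection{XOR Functions and Approximate Rank}
For $f\colon\ftwo^n\to\R$ write $f^+(x,y)=f(x+y)$. The rank of this matrix is the number of nonzero Fourier coefficients of $f$. The exact log-rank conjecture is open even for such matrices; see~\cite{Zha26} for recent work.

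The counterexample of~\cite{CMS20} is an XOR function called Sink. It has approximate rank $O(n^2)$ and randomized complexity $\Theta(\sqrt n)$, which is a quartic gap. Its quantum complexity is polynomially large too~\cite{ABT19,SdW19}. Chattopadhyay, Garg and Sherif~\cite{CGS21} then found unions of subspaces that are approximated by $O(n^3)$ Fourier characters and need randomized \emph{parity decision trees} of depth $\Omega(n)$. They left the communication lower bound open, since no general theorem transfers such bounds to two-player protocols.

\begin{question}\label{q:main}
Is there a total function on $n$-bit inputs with approximate rank $n^{O(1)}$ and randomized communication complexity $\Omega(n)$? Can the gap between the two measures be cubic?
\end{question}

On the side of upper bounds, G\'al and Syed~\cite{GS21} gave quantum protocols of cost $O(\sqrt r\log r)$ for approximate rank $r$. Exact rank $r$ gives deterministic protocols of the same cost~\cite{Lov16}. For randomized protocols we know of no earlier bound in terms of approximate rank alone that is better than $O(r)$.

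\subsection{Our Results}
We answer the first part of Question~\ref{q:main} in the affirmative, and the second up to a logarithmic factor. Table~\ref{tab:results} compares the separations.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|}\hline
Model & Approximate rank & Lower bound & Result\\\hline
Communication & $O(n^2)$ & $\Omega(\sqrt n)$ & \cite{CMS20}\\\hline
Parity decision trees & $O(n^3)$ & $\Omega(n)$ & \cite{CGS21}\\\hline
Communication & $O(n^{3+\delta})$ & $\Omega(n)$ & Theorem~\ref{thm:linear}\\\hline
Communication & $O(n^3/\log^2n)$ & $\Omega(n/\log n)$ & Theorem~\ref{thm:cubic}\\\hline
\end{tabular}
\caption{Randomized lower bounds for total XOR functions on $n$ bits}\label{tab:results}
\end{table}

\begin{itemize}
\item \textbf{Linear communication.} Polynomial approximate rank does not allow any asymptotic saving over sending the whole input.
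\begin{theorem}\label{thm:linear}
For every constant $\delta>0$ and infinitely many $n$ there is $f\colon\ftwo^n\to\{0,1\}$ with $\ark(f^+)=O(n^{3+\delta})$ and $R(f^+)=\Omega(n)$.
\end{theorem}
These functions also have polynomial approximate \emph{nonnegative} rank (Corollary~\ref{cor:nonneg}).

\item \textbf{Cubic gap.} Other parameters in the same construction remove the factor $n^\delta$.
\begin{theorem}\label{thm:cubic}
For infinitely many $n$ there is $f\colon\ftwo^n\to\{0,1\}$ with $r=\ark(f^+)=O(n^3/\log^2n)$ and $R(f^+)=\Omega(n/\log n)$. In particular $R(f^+)=\Omega((r/\log r)^{1/3})$.
\end{theorem}

\item \textbf{Upper bound.} Randomized communication is always sublinear in approximate rank.
\begin{theorem}\label{thm:upper}
Every Boolean matrix $F$ of approximate rank $r\ge2$ satisfies $R(F)=O((r\log r)^{2/3})$.
\end{theorem}
\end{itemize}

The worst-case exponent of $R$ as a function of $\ark$ therefore lies in $[1/3,2/3]$, where the previous interval was $[1/4,1]$. We do not determine it. Our functions also differ from those of~\cite{CGS21}, and we do not prove a lower bound for their particular examples.

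\subsection{Overview and Techniques}
\subsubsection{Sampling and Independent Parities}
Our proof is related to two principles that Yaroslavtsev and Zhou~\cite{YZ19} develop for \emph{real-valued} XOR functions. First, a function of small spectral norm is approximated by a few parities sampled from its spectrum, a method that goes back to~\cite{BS92}. Second, a message of $c$ bits can noticeably bias only $O(c)$ linearly independent parities, as shown for Boolean functions in~\cite{KMSY18}. We apply the first principle to a real-valued score, the fraction of local tests that an input passes. Lemma~\ref{lem:shearer} resembles the second, but concerns a family of tests that is much too large to be linearly independent.

\subsubsection{Disjoint Copies of a Testable Set}
Sink is a disjoint union of $m$ subcubes, so its spectral norm is at most $m$. Its lower bound $\Omega(m)$ follows from Shearer's inequality, because each variable is fixed by only two subcubes. The price is one variable for each pair of subcubes, so that $n\approx m^2$. The examples of~\cite{CGS21} fit $m$ subspaces into dimension $O(m)$, where Shearer's inequality no longer applies.

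We replace the subspace by a nonlinear set $S$, the matrices of rank at most one with entries in an algebraic geometry code. Membership in $S$ is tested at a random point of the underlying curve, in the manner of algebraic Merlin--Arthur protocols~\cite{AW09,Rub18}. Our function is the union of $m$ random affine copies of $S$. Every input has a noticeable score for only a few copies, so the sum of the cubes of the scores approximates the function (Section~\ref{sec:copies}).

\subsubsection{Rectangles and Bounded Independence}
The set $S$ contains many subspaces, and any fixed nonzero parity is unlikely to vanish on a random one of them (Section~\ref{sec:base}). Averaging over this subspace acts like noise: it damps all but a small set of Fourier characters. The characters that remain, taken from different copies, satisfy no short linear relation.

This is the setting of ``bounded independence plus noise'' of Haramaty, Lee and Viola~\cite{HLV18}. We adapt the telescoping argument of Forbes and Kelley~\cite{FK18} to obtain a substitute for Shearer's inequality (Section~\ref{sec:lower}). A corruption argument as in~\cite{CMS20} then finishes the proof.

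\subsubsection{Upper Bound}
Rothvoss~\cite{Rot14} bounds communication by putting the row vectors of a matrix in John's position. In Section~\ref{sec:upper} we use a position that controls the Gaussian widths of both players' sets of vectors. Each player sends a coarse approximation of his or her vector, and the inner product of the two short remainders is estimated by sampling.

\section{Basics of Fourier Sampling}
Logarithms are to base $2$. Expectations, inner products and norms of functions on $\ftwo^n$ refer to the uniform measure. We write $\chi_\alpha(x)=(-1)^{\alpha\cdot x}$ and $\hat h(\alpha)=\langle h,\chi_\alpha\rangle$. The \emph{spectral norm} is $\|\hat h\|_1=\sum_\alpha|\hat h(\alpha)|$. It is subadditive and submultiplicative, and it does not increase when $h$ is composed with an affine map.

The following is the uniform-error form of the sampling bound in~\cite{BS92,YZ19}.

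\begin{proposition}[Fourier $\ell_1$-sampling]\label{prop:sampling}
Let $f\colon\ftwo^n\to\{0,1\}$. If $\|f-\Phi\|_\infty\le1/6$ and $\|\hat\Phi\|_1\le N$ with $N\ge1$, then $\ark(f^+)=O(N^2n)$.
\end{proposition}
\begin{proof}
Assume $\Phi\ne0$ and draw $\alpha$ with probability $|\hat\Phi(\alpha)|/\|\hat\Phi\|_1$. For each $z$, the variable $\|\hat\Phi\|_1\operatorname{sgn}(\hat\Phi(\alpha))\chi_\alpha(z)$ lies in $[-N,N]$ and has mean $\Phi(z)$. By Hoeffding's inequality and a union bound over $z$, some average of $O(N^2n)$ such samples is within $1/6$ of $\Phi$ everywhere. Each matrix $\chi_\alpha^+$ has rank one.
\end{proof}

For a subspace $V\subseteq\ftwo^n$ let $(P_Vh)(x)=\E_{v\in V}h(x+v)$. This is the orthogonal projection that keeps the Fourier coefficients in $V^\perp$.

\begin{definition}[Survival probability and weight]
For a random subspace $\bV$, the \emph{survival probability} of $\alpha$ is $\pi(\alpha)=\Pr[\alpha\in\bV^\perp]$, and its \emph{weight} is $w(\alpha)=\log(1/\pi(\alpha))$.
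\end{definition}
Weights are nonnegative and $w(0)=0$. Our random subspaces equal $\{0\}$ with positive probability, so all weights are finite.

\section{Hard Functions of Small Spectral Norm}
In this section we prove the following theorem, in which all hidden constants are absolute.

\begin{theorem}\label{thm:main}
Let $\ell\ge2^{17}$ be a power of two and let $j\ge2$ be even. There are integers $n=\Theta(\ell^j\log\ell)$ and $m=\Theta(n/j)$, and functions $f\colon\ftwo^n\to\{0,1\}$ and $\Phi\colon\ftwo^n\to\R$, such that
\[
\|f-\Phi\|_\infty\le1/6,\qquad \|\hat\Phi\|_1\le m\ell^{24},\qquad R(f^+)=\Omega(m).
\]
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:linear} and~\ref{thm:cubic}]
Proposition~\ref{prop:sampling} gives $\ark(f^+)=O(m^2n\ell^{48})$. For Theorem~\ref{thm:linear}, fix an even $j\ge48/\delta$ and let $\ell$ grow. Then $m=\Theta(n)$ and $\ell^{48}=O(n^\delta)$. For Theorem~\ref{thm:cubic}, fix $\ell=2^{17}$ and let $j$ grow. Then $m=\Theta(n/\log n)$ and the approximate rank is $O(m^3\log m)$.
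\end{proof}

Throughout the section we set
\[
q=\ell^2,\quad g=(\ell^{j/2}-1)^2,\quad n=16(9g+1)\log q,\quad s=j+5,\quad \sigma=16s,\quad m=\lfloor n/(7\sigma)\rfloor .
\]
Note that $2^{30}\le m\le n/784$.

\subsection{A Testable Set Containing Many Subspaces}\label{sec:base}
The next lemma collects all the algebra that the proof of Theorem~\ref{thm:main} needs.

\begin{lemma}\label{lem:base}
There are a set $S\subseteq\ftwo^n$, a function $X\colon\ftwo^n\to[-1,1]$ and a random subspace $\bV\subseteq S$, with survival probabilities $\pi>0$, such that:
\begin{enumerate}
\item $|S|\le17\cdot2^{7n/16}$.
\item $X\ge1-1/\ell$ on $S$, $|X|\le40/\ell$ outside $S$, and $\|\hat X\|_1\le\ell^8$.
\item $\E_z\exp(nX(z)^2/500)\le6$.
\item $\sum_\alpha\pi(\alpha)^\sigma\le2^{16}$.
\end{enumerate}
\end{lemma}

We use the standard facts about function fields stated in Appendix~\ref{app:fields}. By Fact~\ref{fact:tower} there is a function field over $\F_q$ of genus $g$ with a rational place $P_\infty$ and $T\ge\ell g/2$ other rational places, which we call \emph{points}. Write $L_d=\cL(dP_\infty)$. By Riemann--Roch, the spaces $L_{4g}$, $L_{6g}$ and $L_{10g}$ have dimensions $3g+1$, $5g+1$ and $9g+1$.

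For an $\F_q$-linear functional $\gamma$ on $L_{10g}$ define
\[
\pi_0(\gamma)=\Pr_{p\in L_{4g}}\big[\gamma(pb)=0\text{ for all }b\in L_{6g}\big].
\]
The following estimate is proved in Appendix~\ref{app:products}.

\begin{lemma}\label{lem:products}
$\sum_\gamma\pi_0(\gamma)^s\le2$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:base}]
Identify $\ftwo^n$ additively with the $4\times4$ matrices whose entries lie in $L_{10g}$. Let $S$ be the set of those matrices that have rank at most one over the function field. Let $\mathcal P$ be the set of $4\times4$ matrices over $\F_q$ of rank at most one. Then $|\mathcal P|\le2q^7$, so its density $\beta=|\mathcal P|/q^{16}$ is at most $1/\ell$. Define
\[
X(z)=\Pr_{\text{point }t}[z(t)\in\mathcal P]-\beta .
\]
Finally, choose $a\in L_{4g}^4$ uniformly and let $\bV=\{ab^{\mathsf T}:b\in L_{6g}^4\}$. This is an $\F_q$-subspace contained in $S$. It is $\{0\}$ when $a=0$, so $\pi>0$.

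\smallskip\noindent\emph{Part 1.} A matrix of rank one is determined by the position of a nonzero entry and the seven entries in that row and column. Hence $|S|\le1+16|L_{10g}|^7$, and $|L_{10g}|=2^{n/16}$.

\smallskip\noindent\emph{Part 2.} If $z\in S$, all its $2\times2$ minors vanish, so $X(z)=1-\beta$. Otherwise some minor is a nonzero element of $L_{20g}$, which vanishes at no more than $20g$ points. Then $-\beta\le X(z)\le20g/T\le40/\ell$.

By Cauchy--Schwarz and Parseval, the indicator of $\mathcal P$ has spectral norm at most $|\mathcal P|^{1/2}\le q^4=\ell^8$. Subtracting its mean, composing with the linear map $z\mapsto z(t)$ and averaging over $t$ do not increase this norm.

\smallskip\noindent\emph{Part 3.} The functions in $L_{10g}$ that vanish at $2g$ given points form a space of dimension $7g+1$, so evaluation at these points is onto $\F_q^{2g}$. Thus for uniform $z$ the matrices $z(t)$ are uniform and $2g$-wise independent. The moments of $X$ up to order $2g$ are therefore the same as under full independence. Integrating Hoeffding's tail bound $2e^{-2Ty^2}$ gives
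\[
\E X^{2k}\le 2\,k!/(2T)^k\qquad(0\le k\le g).
\]
For $k>g$ we use $X^{2k}\le X^{2g}$. With $\theta=g\ln\ell$ we have $\theta/(2T)\le1/2$ and $g/(2T)\le1/\ell$, so
\[
\E e^{\theta X^2}\le2\sum_{k<g}\Big(\frac{\theta}{2T}\Big)^k+2e^\theta\Big(\frac g{2T}\Big)^g\le4+2 .
\]
It remains to note that $n\le320g\log\ell\le500\theta$.

\smallskip\noindent\emph{Part 4.} Each character has the form $z\mapsto(-1)^{\operatorname{Tr}\Gamma(z)}$ for a unique $\F_q$-linear functional $\Gamma(z)=\sum_{k,k'}\gamma_{kk'}(z_{kk'})$. It is trivial on $\bV$ exactly when
\[
\sum_k\gamma_{kk'}(a_kb)=0\qquad\text{for all $k'$ and all }b\in L_{6g}.
\]
Fix $k,k'$ and all coordinates of $a$ except $a_k$. This condition then confines $a_k$ to at most one coset of the subspace in the definition of $\pi_0(\gamma_{kk'})$. Hence $\pi(\Gamma)\le\pi_0(\gamma_{kk'})$ for each of the sixteen pairs $(k,k')$. By Lemma~\ref{lem:products},
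\[
\sum_\Gamma\pi(\Gamma)^{16s}\le\sum_\Gamma\prod_{k,k'}\pi_0(\gamma_{kk'})^s\le2^{16}.\qedhere
\]
\end{proof}

\subsection{Random Copies and Their Approximation}\label{sec:copies}
Given invertible linear maps $A_1,\dots,A_m$ on $\ftwo^n$ and shifts $b_1,\dots,b_m\in\ftwo^n$, define
\[
S_i=A_iS+b_i,\qquad X_i(z)=X(A_i^{-1}(z+b_i)),\qquad \bV_i=A_i\bV .
\]
Then $b_i+\bV_i\subseteq S_i$. If $w$ is the weight function of $\bV$, that of $\bV_i$ is $w_i(\alpha)=w(A_i^{\mathsf T}\alpha)$. The \emph{weight of a tuple} $(\alpha_1,\dots,\alpha_k)$, for $k\le m$, is $\sum_{i\le k}w_i(\alpha_i)$.

\begin{lemma}\label{lem:copies}
The maps and shifts can be chosen so that:
\begin{enumerate}
\item[(a)] The sets $S_1,\dots,S_m$ are pairwise disjoint.
\item[(b)] $\sum_iX_i(z)^2\le500$ for every $z$.
\item[(c)] Distinct tuples $(\alpha_1,\dots,\alpha_m)$ of weight at most $2m$ have distinct sums $\alpha_1+\dots+\alpha_m$.
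\end{enumerate}
\end{lemma}
\begin{proof}
Choose all maps and shifts independently and uniformly. For fixed $z$, the points $A_i^{-1}(z+b_i)$ are independent and uniform. So (a) fails with probability at most $m^2|S|^22^{-n}\le289m^22^{-n/8}$. By part 3 of Lemma~\ref{lem:base}, Markov's inequality and a union bound over $z$, property (b) fails with probability at most $2^n6^me^{-n}$.

For (c), let $\mathcal T$ be the set of tuples $(\xi_1,\dots,\xi_m)$ with $\sum_iw(\xi_i)\le2m$. It does not depend on the maps. By part 4 of Lemma~\ref{lem:base},
\[
|\mathcal T|\le2^{2m\sigma}\Big(\sum_\xi\pi(\xi)^\sigma\Big)^m\le2^{(2\sigma+16)m}\le2^{3n/7}.
\]
The tuples in (c) are those with $\alpha_i=A_i^{-\mathsf T}\xi_i$ for some $\xi\in\mathcal T$. Suppose $\xi,\xi'\in\mathcal T$ differ in coordinate $i$. Then $A_i^{-\mathsf T}(\xi_i+\xi_i')$ is a uniform nonzero vector, independent of the other maps. The two sums thus agree with probability at most $1/(2^n-1)$, and (c) fails with probability at most $2^{6n/7}/(2^n-1)$.

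Since $2^{30}\le m\le n/784$, the three failure probabilities add up to less than one.
\end{proof}

Fix such a choice. Let $f$ be the indicator of $S_1\cup\dots\cup S_m$, and let $\Phi=\sum_iX_i^3$.

\begin{lemma}\label{lem:approx}
$\|f-\Phi\|_\infty\le1/6$ and $\|\hat\Phi\|_1\le m\ell^{24}$.
\end{lemma}
\begin{proof}
Fix $z$. By (b), the indices $i$ with $z\notin S_i$ contribute at most $(40/\ell)\sum_iX_i(z)^2\le20000/\ell$ to $\Phi(z)$ in absolute value. By (a), there is one further index if $f(z)=1$ and none otherwise. Its contribution lies in $[1-3/\ell,1]$. The error is therefore at most $20003/\ell<1/6$. The norm bound follows from $\|\hat X_i\|_1\le\ell^8$ and submultiplicativity.
\end{proof}

\subsection{Communication Lower Bound}\label{sec:lower}
We first show that bounded functions whose Fourier mass decays with the weights $w_i$ behave almost as if they were independent. Set $\lambda=1/100$.

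\begin{lemma}\label{lem:product}
Let $h_1,\dots,h_m\colon\ftwo^n\to[-1,1]$ have mean zero and satisfy $\sum_\alpha2^{w_i(\alpha)}\hat h_i(\alpha)^2\le1$ for each $i$. Then $\E\prod_i(1+\lambda h_i)\le2$.
\end{lemma}
\begin{proof}
Let $G_i=1+\lambda h_i$. In the expansion of $G_1\cdots G_k$, the tuple $\vec\alpha=(\alpha_1,\dots,\alpha_k)$ contributes the \emph{term} $c(\vec\alpha)\chi_{\alpha_1+\dots+\alpha_k}$, where $c(\vec\alpha)=\prod_{i\le k}\hat G_i(\alpha_i)$. By assumption,
\begin{equation}\label{eq:mass}
\sum_{\vec\alpha}2^{\mathrm{weight}(\vec\alpha)}c(\vec\alpha)^2\le(1+\lambda^2)^k .
\end{equation}
Padding with zeros and applying Lemma~\ref{lem:copies}(c), we see that the terms of length $k$ and weight at most $2m$ are pairwise orthogonal. Define three functions:
\begin{itemize}
\item $B_k$ is the sum of the terms of length $k$ and weight at most $m$, with $B_0=1$.
\item $H_k$ is the sum of the terms of length $k$ and weight greater than $m$ for which the prefix $(\alpha_1,\dots,\alpha_{k-1})$ has weight at most $m$ and $w_k(\alpha_k)\le m$.
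\item $J_k=\sum_{\alpha:\,w_k(\alpha)>m}\hat G_k(\alpha)\chi_\alpha$.
\end{itemize}
Since weights are nonnegative, $B_{k-1}G_k=B_k+H_k+B_{k-1}J_k$. Telescoping gives
\[
\prod_{i=1}^mG_i=B_m+\sum_{k=1}^m(H_k+B_{k-1}J_k)\prod_{i>k}G_i .
\]
The zero tuple is the only tuple in $B_m$ whose sum is zero, so $\E B_m=1$. All terms in $H_k$ have weight in $(m,2m]$. Orthogonality and~\eqref{eq:mass} thus give
\[
\|H_k\|_2^2\le2^{-m}(1+\lambda^2)^m,\qquad\|B_{k-1}\|_2^2\le(1+\lambda^2)^m .
\]
The assumption on $h_k$ gives $\|J_k\|_2^2\le2^{-m}$. By Cauchy--Schwarz, both $\|H_k\|_1$ and $\|B_{k-1}J_k\|_1$ are at most $((1+\lambda^2)/2)^{m/2}$. Finally $|G_i|\le1+\lambda$, so
\[
\E\prod_iG_i\le1+2m\Big((1+\lambda)\sqrt{(1+\lambda^2)/2}\Big)^m\le1+2m(3/4)^m\le2.\qedhere
\]
\end{proof}

Let $c=m/10^4-1$. Call a set $A\subseteq\ftwo^n$ \emph{large} if $|A|\ge2^{n-c}$, and write $\varphi_A=2^n\mathbf 1_A/|A|$ for its density function. In the rest of the section $i$ is uniform in $[m]$ and $V$ is drawn from $\bV_i$. The next lemma takes the place of Shearer's inequality.

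\begin{lemma}\label{lem:shearer}
Every large set $A$ satisfies $\E_{i,V}\|P_V\varphi_A-1\|_1\le0.04$.
\end{lemma}
\begin{proof}
For a subspace $V$ let $u_V=\operatorname{sgn}(P_V\varphi_A-1)$, which is constant on the cosets of $V$. Define
\[
h_i=\tfrac12\E_{V\sim\bV_i}\big[u_V-\hat u_V(0)\big].
\]
Then $|h_i|\le1$ and $h_i$ has mean zero. Since $P_Vu_V=u_V$,
\[
\langle\varphi_A,h_i\rangle=\tfrac12\E_{V\sim\bV_i}\langle\varphi_A-1,u_V\rangle=\tfrac12\E_{V\sim\bV_i}\|P_V\varphi_A-1\|_1 .
\]
The coefficient $\hat u_V(\alpha)$ vanishes unless $\alpha\in V^\perp$. Cauchy--Schwarz therefore gives
\[
\hat h_i(\alpha)^2\le2^{-w_i(\alpha)}\E_{V\sim\bV_i}\hat u_V(\alpha)^2 .
\]
By Parseval's identity the functions $h_i$ satisfy the assumptions of Lemma~\ref{lem:product}.

Now use $\ln(1+y)\ge y-y^2$ for $|y|\le1/2$, Jensen's inequality and $\varphi_A\le2^c$:
\[
\lambda\sum_i\langle\varphi_A,h_i\rangle-\lambda^2m\le\E_{x\in A}\ln\prod_i(1+\lambda h_i(x))\le\ln(2^c\cdot2)\le c+1 .
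\]
The average of $\langle\varphi_A,h_i\rangle$ over $i$ is thus at most $\lambda+(c+1)/(\lambda m)=0.02$.
\end{proof}

Let $U$ be the uniform distribution on pairs $(x,y)$. Let $\mu$ be the distribution of $(x,\,x+b_i+v)$, where $x\in\ftwo^n$ and $v\in V$ are uniform. It is supported on pairs with $f^+(x,y)=1$.

\begin{lemma}\label{lem:rectangle}
If $A$ and $B$ are large, then $\mu(A\times B)\ge0.96\,U(A\times B)$.
\end{lemma}
\begin{proof}
Since $x\mapsto(P_V\varphi_B)(x+b_i)$ is constant on the cosets of $V$,
\[
\frac{\mu(A\times B)}{U(A\times B)}=\E_{i,V}\E_x\big[\varphi_A(x)\,(P_V\varphi_B)(x+b_i)\big]=\E_{i,V}\E_x\big[(P_V\varphi_A)(x)\,(P_V\varphi_B)(x+b_i)\big].
\]
For $y,y'\ge0$ we have $yy'\ge\min(y,1)\min(y',1)\ge1-(1-y)_+-(1-y')_+$. Any function $\psi$ of mean one satisfies $\E(1-\psi)_+=\frac12\|\psi-1\|_1$. By Lemma~\ref{lem:shearer} the ratio is at least $1-0.02-0.02$.
\end{proof}

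We can now complete the proof of the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:approx} it remains to bound $R(f^+)$. Suppose that a protocol for $f^+$ uses at most $c-2$ bits. Each value of the public coins partitions the inputs into at most $2^{c-2}$ rectangles. Let $Z$ be the union of those with output $0$.

The rectangles with a side that is not large have total $U$-measure at most $2^{c-2}2^{-c}=1/4$. Lemma~\ref{lem:rectangle} applies to all the others, so $\mu(Z)\ge0.96\,(U(Z)-1/4)$.

Under $U$ the function equals $1$ with probability at most $m|S|2^{-n}\le0.01$. Averaging over the coins, correctness therefore gives $\E U(Z)\ge0.66$ and $\E\mu(Z)\le1/3$. This is a contradiction, because $0.96\cdot0.41>1/3$. Hence $R(f^+)>c-2=\Omega(m)$.
\end{proof}

The same functions have short nonnegative approximations. The \emph{approximate nonnegative rank} of $F$ is the least number of nonnegative rank-one matrices whose sum is within $1/3$ of $F$ in every entry.

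\begin{corollary}\label{cor:nonneg}
The matrix $f^+$ has approximate nonnegative rank $n^{O(1)}$.
\end{corollary}
\begin{proof}
The fraction $X_i+\beta$ of passed tests equals $1$ on $S_i$ and is at most $40/\ell\le\ell^{-1/2}$ elsewhere. For $k=\lceil2\log(6m)/\log\ell\rceil$, the sum $\sum_i(X_i+\beta)^k$ is therefore within $1/6$ of $f$. This sum is $m$ times the probability that a random copy passes the tests at $k$ independent random points.

As in Proposition~\ref{prop:sampling}, some $O(m^2n)$ samples of this event approximate the sum within $1/6$ everywhere. Each sampled event depends on $16k$ symbols of $\F_q$, all of them affine functions of $x+y$. Its matrix is thus a sum of at most $q^{16k}=n^{O(1)}$ indicators of rectangles.
\end{proof}

\section{Protocols from Approximate Rank}\label{sec:upper}
In this section we prove Theorem~\ref{thm:upper}. We use two classical facts from convex geometry, stated in Appendix~\ref{app:convex}, and the following standard protocol (see e.g.~\cite{KNR99}).

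\begin{fact}\label{fact:inner}
Suppose Alice and Bob hold real vectors of Euclidean norm at most $\rho$, where $\rho\ge1$. With public coins and one message of $O(\rho^4)$ bits from Alice, Bob can estimate their inner product within $1/20$ with probability at least $2/3$.
\end{fact}
\begin{proof}
Each player uses a separate extra coordinate to make the norm exactly $\rho$. The inner product is then $\rho^2\cos\vartheta$, where $\vartheta$ is the angle between the vectors. A random hyperplane separates them with probability proportional to $\vartheta$. Alice sends her sides of $O(\rho^4)$ shared random hyperplanes, from which Bob estimates $\vartheta$ within $1/(20\rho^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Subtract $1/2$ from every entry of an optimal approximation of $F$. The resulting matrix $M$ has rank $d\le r+1$ and entries in $[-1,1]$. Moreover $M\ge1/6$ where $F=1$, and $M\le-1/6$ where $F=0$.

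Write $M(x,y)=\langle u_x,v_y\rangle$ with the vectors $u_x$ spanning $\R^d$, and let $K$ be the convex hull of all $\pm u_x$. Then $v_y\in K^\circ$ for all $y$. Applying an invertible map to the $u_x$ and its inverse transpose to the $v_y$ preserves $M$. By Fact~\ref{fact:position} we may therefore assume that $K$ and $K^\circ$ both have Gaussian width $O(\sqrt{r\log r})$.

Set $\rho=(r\log r)^{1/6}$ and fix maximal $\rho$-separated subsets of $K$ and of $K^\circ$. By Fact~\ref{fact:sudakov}, a point of either subset can be named with $O(r\log r/\rho^2)$ bits. Alice rounds $u=u_x$ to a point $\bar u$ of the first subset with $\|u-\bar u\|_2\le\rho$. Bob rounds $v=v_y$ to a point $\bar v$ of the second in the same way. We have
\[
\langle u,v\rangle=\langle\bar u,v\rangle+\langle u-\bar u,\bar v\rangle+\langle u-\bar u,v-\bar v\rangle .
\]
The protocol has three steps.
\begin{enumerate}
\item Alice sends $\bar u$ and the message of Fact~\ref{fact:inner} for the vector $u-\bar u$.
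\item Bob computes the first term and estimates the third. He sends $\bar v$ and the sum of these two numbers, rounded to within $1/100$. The sum has magnitude at most $1+\rho^2$, so it takes $O(\log r)$ bits.
\item Alice adds the second term and announces whether the result is positive.
\end{enumerate}
With probability at least $2/3$ the total error is at most $1/20+1/100<1/6$, and then the answer is correct. The cost is $O(r\log r/\rho^2+\rho^4+\log r)=O((r\log r)^{2/3})$.
\end{proof}

\appendix
\section{Background}
\subsection{Function Fields}\label{app:fields}
Consider a function field of genus $g$ with full constant field $\F_q$. For a divisor $D$, the space $\cL(D)$ consists of $0$ and all $u$ with $\dv u+D\ge0$.

\begin{fact}[See~\cite{Sti09}]\label{fact:fields}\leavevmode
\begin{enumerate}
\item For nonzero $u\in\cL(D)$, the divisor $\dv u+D$ is effective of degree $\deg D$.
\item (Riemann--Roch.) If $\deg D\ge2g-1$, then $\dim\cL(D)=\deg D+1-g$.
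\item (Hasse--Weil.) There are at most $q^e+1+2gq^{e/2}\le(2g+2)q^e$ places of degree $e$.
\item Extending the constant field to its algebraic closure preserves the genus, degrees of divisors and placewise minima of divisors. A basis of $\cL(D)$ remains a basis.
\end{enumerate}
\end{fact}

\begin{fact}[\cite{GS96}]\label{fact:tower}
For every prime power $\ell$ and every even $j\ge2$, there is a function field with full constant field $\F_{\ell^2}$, genus $(\ell^{j/2}-1)^2$ and at least $(\ell-1)\ell^j$ rational places.
\end{fact}

\subsection{Convex Geometry}\label{app:convex}
For an origin-symmetric convex body $K\subseteq\R^d$, its polar is $K^\circ=\{v:\langle u,v\rangle\le1\text{ for all }u\in K\}$. Its \emph{Gaussian width} is $W(K)=\E\max_{u\in K}\langle u,\mathbf g\rangle$, where $\mathbf g$ is a standard Gaussian vector.

\begin{fact}[The $MM^*$ estimate of Figiel, Tomczak-Jaegermann and Pisier; see~\cite{Pis89}]\label{fact:position}
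Every such body has an invertible linear image $K'$ with $W(K')\,W(K'^\circ)=O(d\log(d+1))$. After rescaling, the two widths are equal.
\end{fact}

\begin{fact}[Sudakov's inequality; see~\cite{Pis89}]\label{fact:sudakov}
If $N$ points of $K$ have pairwise Euclidean distances at least $\rho$, then $\log N=O(W(K)^2/\rho^2)$.
\end{fact}

\section{Missing Proofs}
\subsection{Proof of Lemma~\ref{lem:products}}\label{app:products}
Draw $p_1,\dots,p_s$ independently and uniformly from $L_{4g}$, and let
\[
Y=p_1L_{6g}+\dots+p_sL_{6g}\subseteq L_{10g}.
\]
A functional $\gamma$ vanishes on $Y$ with probability $\pi_0(\gamma)^s$. Counting the functionals that vanish on $Y$ gives
\begin{equation}\label{eq:codim}
\sum_\gamma\pi_0(\gamma)^s=\E q^{\operatorname{codim}Y}.
\end{equation}
If the $p_k$ are not all zero, let $D$ be the placewise minimum of the effective divisors $\dv p_k+4gP_\infty$ over the nonzero $p_k$. Then $D\ge0$ and $\deg D\le4g$. The next lemma is the classical base-point-free pencil trick~\cite{ACGH85}, whose proof we include.

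\begin{lemma}\label{lem:pencil}
If the $p_k$ are not all zero, then $\operatorname{codim}Y\le\deg D$.
\end{lemma}
\begin{proof}
By Fact~\ref{fact:fields} we may work over the algebraic closure of $\F_q$. Let $u$ be one of the nonzero $p_k$. For each place in the support of $\dv u+4gP_\infty$, consider the elements $v$ of the span of the $p_k$ for which $v=0$ or $\dv v+4gP_\infty$ exceeds $D$ at that place. They form a proper subspace. Since the constant field is infinite, some $v$ in the span avoids these finitely many subspaces. For this $v$,
\[
\min(\dv u,\dv v)=D-4gP_\infty .
\]
The map $(a,b)\mapsto ua+vb$ sends $L_{6g}\times L_{6g}$ into $Y$. Its kernel consists of the pairs $(vh,-uh)$ with both entries in $L_{6g}$, which means $h\in\cL(D+2gP_\infty)$. By Riemann--Roch the kernel has dimension $\deg D+g+1$. Hence
\[
\dim Y\ge2(5g+1)-(\deg D+g+1)=\dim L_{10g}-\deg D.\qedhere
\]
\end{proof}

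\begin{proof}[Proof of Lemma~\ref{lem:products}]
Fix an effective divisor $D_0$ of degree $e\le4g$. We claim that a uniform $p\in L_{4g}$ lies in $\cL(4gP_\infty-D_0)$ with probability at most $q^{-e/2}$.

If $e\le2g+1$, Riemann--Roch shows that the probability is $q^{-e}$. Otherwise, add a multiple of $P_\infty$ to $4gP_\infty-D_0$ to raise its degree to $2g-1$. This shows that the space has dimension at most $g$, so the probability is at most $q^{-2g-1}\le q^{-e/2}$. The claim follows, and with it $\Pr[D=D_0]\le q^{-se/2}$.

Put $y=q^{1-s/2}=\ell^{2-s}$. The event that all $p_k$ are zero contributes $q^{9g+1-s(3g+1)}\le1/q$ to~\eqref{eq:codim}. By Lemma~\ref{lem:pencil}, the remaining outcomes contribute at most
\[
\sum_{D_0\ge0}y^{\deg D_0}=\prod_{\text{places }P}\frac1{1-y^{\deg P}}\le\exp\Big(2\sum_{e\ge1}(2g+2)(qy)^e\Big)\le\exp\big(8(g+1)\ell^{4-s}\big).
\]
Here we used the Hasse--Weil bound and $qy=\ell^{4-s}\le1/2$. Since $g+1\le\ell^j$ and $s=j+5$, the last expression is at most $e^{8/\ell}$. The total is at most $e^{8/\ell}+1/q\le2$.
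\end{proof}

\end{document}
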